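\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gr}{\operatorname{gr}}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{center}
{\Large\bf Quantum integrals of deformed Calogero-Moser problems for all generalized root systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small {\bf Abstract.} The deformed Calogero-Moser-Sutherland operators of Sergeev and Veselov, trigonometric and elliptic, are shown to be integrable for every generalized root system and every value of the deformation parameter. In the trigonometric case the whole algebra of invariant integrals is determined. In the elliptic case, which includes the deformed Inozemtsev operator, every homogeneous quasi-invariant is the highest symbol of an integral. The same construction proves the conjecture of Chalykh, Etingof and Oblomkov that all generalized Lam\'e operators are algebraically integrable.}

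\section{Introduction}

The quantum Calogero-Moser-Sutherland (CMS) operator of a system of vectors $R$ in an $N$-dimensional complex Euclidean space $V$ is
\begin{equation}\label{L}
L=\Delta-\sum_{\alpha\in R_+}c_\alpha\,\phi((\alpha,x)),\qquad
c_\alpha=m_\alpha(m_\alpha+2m_{2\alpha}+1)(\alpha,\alpha).
\end{equation}
Here $\phi(z)$ is $z^{-2}$, $\sinh^{-2}z$ or $\wp(z)$ in the rational, trigonometric and elliptic cases respectively. The substitution $x\to ix$ gives the form used in \cite{SV}. The operator is called {\it integrable} if it is one of $N$ algebraically independent commuting differential operators. For ordinary root systems \cite{OP} integrability is known from the work of Heckman and Opdam \cite{HO} and, in the elliptic case, of Cherednik \cite{Cher} and of Oshima and Sekiguchi \cite{OS}.

Integrable examples without full reflection symmetry were found by Chalykh, Feigin and Veselov (see \cite{CFV}). Sergeev and Veselov \cite{SV} included them in a family attached to Serganova's generalized root systems \cite{Serga}. It consists of the classical series $A(n,m)$, $BC(n,m)$ and the exceptional cases $G(1,2)$, $AB(1,3)$, $D(2,1,\lambda)$. The roots are divided into real and imaginary ones, the reflections in the real roots generate a finite group $W_0$, and the scalar product $B=(\ ,\ )$ depends on a deformation parameter $k$.

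Two algebras of $W_0$-invariant polynomials on $V$ govern the integrals. They are defined by the following conditions on the hyperplane $(\alpha,x)=0$, for each imaginary root $\alpha$:
$$
\Lambda_{R,B}:\quad p(x+\alpha)=p(x-\alpha),\qquad\qquad
\Lambda^0_{R,B}:\quad \partial_\alpha p(x)=0 .
$$
(The shift by $\alpha/2$ in \cite{SV} differs from ours by a rescaling of $x$.) The main theorem of \cite{SV} gives, for {\it classical} $R$ and {\it generic} $k$, a monomorphism $\chi$ from $\Lambda_{R,B}$ to differential operators which takes $x^2=(x,x)$ to the trigonometric operator $L$. It was conjectured there that the exceptional operators and the elliptic versions are integrable, and suggested that $\gr\Lambda_{R,B}=\Lambda^0_{R,B}$ for all $R$ and $k$.

Since then the rational case has been settled by Berest and Chalykh \cite{BC}, for a wider class of configurations. Other constructions of the trigonometric integrals for the classical series are given in \cite{SV2,SV3}. For special couplings, deformed operators can be obtained by restricting Dunkl operators to intersections of mirrors; see \cite{F} and \cite{FVV}, where an elliptic version of this approach is also mentioned. In the elliptic case Khodarinova \cite{Kh} treated type $A$ with one particle of the second kind, and Halln\"as, Langmann, Noumi and Rosengren \cite{HLNR} proved the integrability of the relativistic model of type $A(n,m)$. We know of no earlier proof, for general parameters, in the exceptional trigonometric and elliptic cases or in the elliptic $BC(n,m)$ case.

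Let $\cZ$ be the algebra of all periodic $W_0$-invariant differential operators commuting with $L$ (see Sections 2 and 6 for the precise definition). It is filtered by order.

\begin{main}
Let $R$ be any irreducible generalized root system with any admissible deformation, $k\neq-1$.

1) In the trigonometric case the Harish-Chandra homomorphism is an isomorphism of $\cZ$ onto $\Lambda_{R,B}$. Its inverse $\chi$ satisfies $\chi(x^2)=L$.

2) In the elliptic case, and also for the deformed Inozemtsev operator, $\cZ$ is commutative and $\gr\cZ=\Lambda^0_{R,B}$.

3) $\gr\Lambda_{R,B}=\Lambda^0_{R,B}$.

For $k=-1$ part 3) remains true, and parts 1), 2) hold with the larger algebra $\C[V]^{W_0}$ in place of $\Lambda_{R,B}$ and $\Lambda^0_{R,B}$. In particular the monomorphism $\chi$ always exists, and all these operators are integrable.
\end{main}

At $k=-1$ the imaginary roots are isotropic and drop out of $L$, so this case is not new.

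Integrability itself turns out to depend only on the local behaviour of the potential near its poles. As a result we also prove the conjecture of Chalykh, Etingof and Oblomkov \cite{CEO} that {\it every generalized Lam\'e operator is algebraically integrable} (Theorem \ref{lame}). In \cite{CEO} this was deduced from an additional assumption of strong Liouville integrability, which was available for root systems and for the known two-dimensional examples. The one-dimensional case is due to Gesztesy and Weikard \cite{GW}.

Several ideas are borrowed. Our class of potentials is the elliptic analogue of the one in \cite{BC}, and the use of spaces of quasi-invariants preserved by $L$ goes back to Chalykh \cite{Ch}. Quasi-periodic formal wave functions on abelian varieties come from Shiota \cite{Sh} and Krichever \cite{Kr}; Krichever extracts ordinary differential operators from them by a finite-dimensionality argument. The $sl_2$-action on differential operators on quasi-invariants is taken from Berest, Etingof and Ginzburg \cite{BEG}. For certain integer parameters, trigonometric and rational quasi-invariants were compared by means of Cherednik algebras by Etingof and Rains \cite[Section 6]{ER}.

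Section 2 introduces the locus potentials and shows that the deformed elliptic operators belong to this class. In Section 3 we construct a formal Bloch function, which gives pseudo-differential integrals. In Section 4 we count how many of them are differential operators, and deduce integrability. Section 5 determines the highest symbols exactly, and Section 6 treats the trigonometric case.

\section{Generalized root systems and locus potentials.}

We identify $V$ with $V^*$ by the non-degenerate form $B$. Recall from \cite[Section 2]{SV} that a deformation is {\it admissible} if $B$ and the multiplicities are $W_0$-invariant, $m_\alpha=1$ for the imaginary roots, and
$$
\psi=\prod_{\alpha\in R_+}\sinh^{-m_\alpha}(\alpha,x)
$$
is an eigenfunction of the trigonometric operator (\ref{L}).

Let $M$ be the lattice generated by $R$. In type $A(n-1,m-1)$ we work, as in \cite{SV}, with all $n+m$ variables and put $M=\bigoplus\Z e_i$. From the classification we need only the following evident facts. The lattice $M$ has rank $N$ and spans $V$. An imaginary root $\alpha$ is primitive in $M$, the only roots proportional to it are $\pm\alpha$, and $(\alpha,\alpha)=0$ exactly when $k=-1$. For $k=-1$ we discard the imaginary roots.

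Let $\Omega$ be the period lattice of $\wp$, with half-periods $\omega_0=0,\omega_1,\omega_2,\omega_3$. For $BC(n,m)$ we have $\Delta=\sum\partial_{x_i}^2+k\sum\partial_{y_j}^2$, and the {\it deformed Inozemtsev operator} is $\Delta-u$, where
\begin{equation}\label{Ino}
\begin{split}
u={}&2k(k+1)\sum_{i<j,\,\pm}\wp(x_i\pm x_j)+2(k^{-1}+1)\sum_{i<j,\,\pm}\wp(y_i\pm y_j)\\
&+2(k+1)\sum_{i,j,\,\pm}\wp(x_i\pm y_j)\\
&+\sum_{i,l}q_l(q_l+1)\wp(x_i+\omega_l)+k\sum_{j,l}s_l(s_l+1)\wp(y_j+\omega_l)
\end{split}
\end{equation}
and $2q_l+1=k(2s_l+1)$ for $l=0,\dots,3$. The factor $k$ before the last sum is present in the trigonometric formula of \cite{SV}, but was omitted there in the elliptic one.

We now describe the general class. Let $\Gamma\subset V$ be a lattice of rank $2N$. Let $\widehat W$ be a group of affine isometries of $V$ with translation subgroup $\Gamma$ and finite group of linear parts $W=\widehat W/\Gamma$. For an affine hyperplane $H$ with non-isotropic normal we use orthonormal coordinates $(t,y)$ in which $H=\{t=0\}$, writing $t=t_H$ when necessary.

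\begin{definition}
A {\it locus potential} is a $\widehat W$-invariant meromorphic function $u$ on $V$ with the following properties. Its poles lie on a locally finite family $\cH$ of such hyperplanes, and along each $H\in\cH$
\begin{equation}\label{exp}
u=\frac{\mu(\mu+1)}{t^2}+v,\qquad v=\sum_{e\ge0}v_e(y)t^e,
\end{equation}
with a constant $\mu=\mu_H$. The family $\cH$ is divided into two $\widehat W$-invariant parts:

1) {\it mirrors}, for which the reflection in $H$ belongs to $\widehat W$;

2) {\it locus hyperplanes}, for which $\mu\in\Z_{>0}$ and $v_1=v_3=\dots=v_{2\mu-1}=0$.

The potential is {\it centred} if in addition

a) $W\subset\widehat W$, and each locus hyperplane is a $\Gamma$-translate of one through $0$;

b) for a $W$-invariant choice of the numbers $\mu_H$ one has $L_0\psi_0=0$, where
$$
L_0=\Delta-\sum_{H\ni0}\frac{\mu_H(\mu_H+1)}{t_H^2},\qquad \psi_0=\prod_{H\ni 0}t_H^{-\mu_H}.
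$$
\end{definition}

By local finiteness $\cH$ consists of finitely many $\Gamma$-orbits, and the image of each $H$ in $V/\Gamma$ is a compact torus.

For $L=\Delta-u$ we denote by $\cZ$ the algebra of $\widehat W$-invariant differential operators which commute with $L$ and have meromorphic coefficients with poles on $\cH$.

Write the momentum as $\xi=(\zeta,\eta)$ in the coordinates dual to $(t,y)$. The algebra $Q$ of {\it quasi-invariants} consists of those $p(\xi)\in\C[V]^W$ which, for each locus hyperplane, have no terms of degree $1,3,\dots,2\mu-1$ in $\zeta$.

\begin{proposition}\label{examples}
The elliptic potential (\ref{L}) of any admissible deformation and the potential (\ref{Ino}) are locus potentials with $W=W_0$. For $k\ne-1$ they are centred and $Q=\Lambda^0_{R,B}$. For $k=-1$ there are no locus hyperplanes.
\end{proposition}

\begin{proof}
Put $\Gamma=\{x:(M,x)\subset\Omega\}$ and $\widehat W=W_0\ltimes\Gamma$. Let $\cH$ consist of the hyperplanes $(\alpha,x)=\omega$ with $\alpha\in R$, $\omega\in\Omega$. The expansions (\ref{exp}) are clear.

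For a real root $\beta$ the reflection in such a hyperplane is $x\mapsto s_\beta x+\omega\beta^\vee$, where $\beta^\vee=2\beta/(\beta,\beta)$. The deformation does not change $s_\beta$, so $(M,\beta^\vee)\subset\Z$. Hence these hyperplanes are mirrors.

Let $\alpha$ be imaginary and $k\neq -1$. Since $\alpha$ is primitive, its hyperplanes are $\Gamma$-translates of $H=\alpha^\perp$. Here $\mu=1$, and we must show that $v_1=0$. Consider first the trigonometric operator and its eigenfunction $\psi=t^{-1}(a_0+a_1t+\dots)$, $a_0\ne0$. The coefficient of $t^{-2}$ in the eigenvalue equation gives $a_1=0$, and then the coefficient of $t^0$ gives $v_1a_0=0$. Thus
\begin{equation}\label{locus}
\sum_{\beta\in R_+,\ \beta\neq\pm\alpha}c_\beta(\alpha,\beta)\,\phi'((\beta,x))=0\quad\text{on }H
\end{equation}
for $\phi=\sinh^{-2}$. Group the roots according to their restrictions to $H$, taken up to sign. The functions $\phi'((\beta,x))$ from different groups are linearly independent, because they decay at different rates along a generic ray in $H$ on which the roots are real. So each group cancels separately. Therefore (\ref{locus}) holds with any odd function in place of $\phi'$, in particular with $\wp'$.

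For (\ref{Ino}) apply $\partial_\alpha=\partial_{x_i}-k\partial_{y_j}$ to the non-singular terms at $x_i=y_j=z$. The terms involving a third particle cancel in pairs. Since $8\wp'(2z)=\sum_l\wp'(z+\omega_l)$, the remaining ones give
$$
\sum_l\Big(q_l(q_l+1)-k^2s_l(s_l+1)+\frac{1-k^2}{4}\Big)\wp'(z+\omega_l)=0 .
$$

Condition b) is the rational limit of the eigenvalue equation for $\psi$, with $\mu_H$ the sum of $m_\alpha$ over the positive roots normal to $H$. For (\ref{Ino}) one uses the admissible deformation of $BC(n,m)$ in which the roots $e_i$ have multiplicity zero and the roots $2e_i$ have multiplicities $q_0$ and $s_0$.
\end{proof}

\section{Local analysis and the formal Bloch function.}

In Sections 3--5, $u$ is a locus potential. Let $F_j$ be the space of rational functions of $\xi$ which are homogeneous of degree $j$. For a differential ring $\mathcal A$ of functions of $x$ let $\Psi(\mathcal A)$ be the algebra of formal pseudo-differential operators
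$$
X=\sum_{j\le d}X_j,\quad X_j\in\mathcal A\otimes F_j,\qquad
XY=\sum_I\frac1{I!}\,\frac{\partial^{|I|}X}{\partial\xi^I}\,\frac{\partial^{|I|}Y}{\partial x^I}.
$$
Differential operators are the elements polynomial in $\xi$. We write $\partial_\xi=\sum\xi_i\,\partial/\partial x_i$ for the derivative in $x$ along $\xi$, and $\Delta_x$ for the Laplacian applied to the coefficients. Thus $[\Delta,X]=2\partial_\xi X+\Delta_xX$.

Let $\cE$ be the ring of $\Gamma$-periodic meromorphic functions with poles on $\cH$, and let $\cC$ be the centralizer of $L$ in $\Psi(\cE)$.

\begin{proposition}\label{bloch}
The algebra $\cC$ is commutative. The highest symbols of its elements do not depend on $x$, and every homogeneous rational function of $\xi$ occurs as such a symbol.
\end{proposition}

The proof needs some information about a single hyperplane $H\in\cH$. We expand all coefficients in $\mathcal M((t))$, where $\mathcal M$ is the field of meromorphic functions on $H$, or on a domain in $H$. An expression is {\it regular} if it contains no negative powers of $t$. The first lemma is a standard one (cf. \cite[Section 3]{CEO}).

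\begin{lemma}\label{reg}
If $\partial_\xi a$ is regular, then so is $a$. If $[\Delta,X]$ is regular, then so is $X$.
\end{lemma}

\begin{proof}
The operator $\partial_\xi=\zeta\partial_t+\partial_\eta$ raises the order of a pole by exactly one. The second claim follows by descending induction on the components of $X$.
\end{proof}

Let $E$ be the set of even non-negative integers if $H$ is a mirror. If $H$ is a locus hyperplane, add to it all odd integers greater than $2\mu$. The series $\sum_{e\in E}g_e(y)t^e$ form a ring $\cO_H$, and $v\in\cO_H$. Put
$$
\theta=t\partial_t,\qquad \ell=\partial_t^2-\mu(\mu+1)t^{-2}=t^{-2}(\theta+\mu)(\theta-\mu-1),
$$
so that $L=\ell+\Delta_y-v$.

Define polynomials $f_j(\theta)$, $j\in\Z$, as follows. For even $j\ge0$ put $f_j=1$, and for even $j<0$ put $t^jf_j(\theta)=\ell^{\,|j|/2}$. For odd $j$ put $f_j=0$ if $H$ is a mirror, and
\begin{equation}\label{fj}
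f_j(\theta)=\prod_{e\in E,\ e+j\notin E}(\theta+\mu-e)
\end{equation}
if $H$ is a locus hyperplane. In the locus case (\ref{fj}) holds for even $j$ as well.

A differential operator over $\mathcal M((t))$ can be uniquely written as $\sum_j t^jD_j(\theta)$, where $D_j$ is a polynomial in $\theta$ whose coefficients are differential operators in $y$. Let $\cB_H$ be the space of those operators for which each $D_j$ is divisible by $f_j$.

\begin{lemma}\label{local}
1) $\cB_H$ is an algebra. It contains $\ell$, $\cO_H$ and $L$, and it preserves $t^{-\mu}\cO_H$.

2) The space $\gr\cB_H$ of highest symbols consists of the regular symbols, polynomial in $\xi$, which involve only monomials $t^a\zeta^b$ with $a+b\in E$. An element of $\cB_H$ of order $d$ has poles of order at most $d$.

3) For a locus hyperplane, a series $f\in\mathcal M((t))$ lies in $t^{-\mu}\cO_H$ if and only if the orders of the poles of $L^if$, $i\ge0$, are bounded.

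4) $\cZ\subset\cB_H$.
\end{lemma}

\begin{proof}
1) In the locus case (\ref{fj}) says that $\cB_H$ is the algebra of all operators preserving $t^{-\mu}\cO_H$. For a mirror use that $t^2\ell$ and $\ell t^2$ are polynomials in $\theta$, and that $\ell(t^{-\mu})=0$.

2) For even $j$ we have $\deg f_j=\max(0,-j)$. For odd $j$ in the locus case, counting even and odd $e$ in (\ref{fj}) separately gives
$$
\deg f_j=\max\big(0,\tfrac{2\mu+1-j}2\big)+\max\big(0,\tfrac{-2\mu-1-j}2\big)=\max\big(0,-j,\tfrac{2\mu+1-j}2\big).
$$
So $f_j\neq0$ and $b\ge\deg f_j$ exactly when $b\ge0$, $j+b\ge0$ and $j+2b\in E$. The symbol of $t^j\theta^b$ is $t^{j+b}\zeta^b$, which gives the first claim. The second follows from $\deg f_j\ge-j$.

3) Necessity follows from 1). If $f\notin t^{-\mu}\cO_H$, then after subtracting an element of this space we may assume that $f$ starts with $g(y)t^{e-\mu}$, $e\notin E$. Then $L^if$ starts with
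$$
\prod_{a=0}^{i-1}(e-2a)(e-2a-2\mu-1)\;g(y)\,t^{e-\mu-2i},
$$
and none of the factors vanishes.

4) Let $P\in\cZ$. In the locus case $P$ preserves $t^{-\mu}\cO_H$ by 3). For a mirror, let $A\in\cB_H$ and let $a$ be the highest symbol of $P-A$. Since $[L,P-A]=-[L,A]\in\cB_H$, the symbol $\partial_\xi a$ is regular, and hence so is $a$. It is also invariant under the reflection, so $a\in\gr\cB_H$. Thus we can change $A$ so as to lower the order of $P-A$. Starting from $A=0$ we arrive at $P\in\cB_H$.
\end{proof}

\begin{lemma}\label{conj}
There is $K_H=1+\sum_{j\ge1}\gamma_j(t\zeta)^{-j}$, $\gamma_j\in\C$, such that $K_H^{-1}LK_H=\Delta-\tilde v$, where $\tilde v$ is regular and has order at most $0$.
\end{lemma}

\begin{proof}
The recursion $2(j+1)\gamma_{j+1}=(j(j+1)-\mu(\mu+1))\gamma_j$, $\gamma_0=1$, gives $\ell K_H=K_H\partial_t^2$. Hence $\tilde v=\sum_{e\in E}v_e(y)K_H^{-1}t^eK_H$, the sum converging $t$-adically in each degree.

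For $e\in E$ the operator $(\operatorname{ad}\ell)^{e+1}t^e$ lies in $\cB_H$. It has order at most $e+1$ and is homogeneous of degree $-e-2$ under dilations of $t$. Its highest symbol must be regular, so the operator is zero. Therefore $(\operatorname{ad}\Delta)^{e+1}(K_H^{-1}t^eK_H)=0$, and $K_H^{-1}t^eK_H$ is regular by Lemma \ref{reg}.
\end{proof}

Let $\cE'$ be the space of meromorphic functions on $V$ whose first derivatives lie in $\cE$. Under translations from $\Gamma$ they change by additive constants.

\begin{lemma}\label{transport}
Let $b\in\cE$, and let $\xi\in V$ be transversal to all $H\in\cH$. Suppose that on the lines parallel to $\xi$ the function $b$ has zero residue at generic points of each $H$. Then $\partial_\xi a=b$ for some $a\in\cE'$.
\end{lemma}

\begin{proof}
Near any point $x_0$ write $x=x_0+s\xi+z$, with $z$ in a complement to $\C\xi$. Choose a small disc $|s|\le\varepsilon$ with no poles on its boundary for small $z$, and integrate $b$ in $s$ from the point $s=\varepsilon$. Integrals over closed contours vanish for generic $z$, and hence by continuity for all $z$. This gives a single-valued local solution. It has poles of bounded order at generic points of the hyperplanes, so it is meromorphic by Hartogs' theorem.

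By Lemma \ref{reg} two local solutions differ by a holomorphic function. They therefore define a Cousin problem on the torus $V/\Gamma$. The map $H^1(V/\Gamma,\C)\to H^1(V/\Gamma,\cO)$ is surjective, so after adding holomorphic functions we may assume that the differences are constant. On the simply connected space $V$ this gives $a\in\cE'$ with the same polar parts as the local solutions. The function $\partial_\xi a-b$ is periodic and holomorphic, hence constant, and we remove it by adding a linear function to $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bloch}]
We look for $K$ with $LK=K\Delta$ whose full symbol is $e^S$, where $S=\sum_{j\ge1}S_j$ and $S_j\in\cE'\otimes F_{-j}$. In other words, $e^{(\xi,x)+S}$ is a formal Bloch eigenfunction. The equations are
\begin{equation}\label{ric}
2\partial_\xi S_{j+1}=b_j,\qquad b_0=u,\quad b_j=-\Delta_xS_j-\sum_{0<i<j}(\nabla_xS_i,\nabla_xS_{j-i})\quad(j>0).
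\end{equation}
Suppose that $S_1,\dots,S_j$ have been found, and note that $b_j\in\cE\otimes F_{-j}$. Let $K'$ have the symbol $\exp(S_1+\dots+S_j)$. Then $LK'-K'\Delta$ equals $-b_j$ up to terms of degree less than $-j$. The same is true of
$$
K_H^{-1}(LK'-K'\Delta)=2\partial_\xi Y+\Delta_xY-\tilde vY,\qquad Y=K_H^{-1}K'.
$$
Here $Y_0=1$ and $\tilde v$ is regular. The components of degrees $0,\dots,-j+1$ show successively, by Lemma \ref{reg}, that $Y_{-1},\dots,Y_{-j}$ are regular. The next component shows that $b_j+2\partial_\xi Y_{-j-1}$ is regular. Hence for generic $\xi$ the function $b_j$ satisfies the residue condition of Lemma \ref{transport}.

So (\ref{ric}) is solvable for generic $\xi$. The solution lies in a fixed finite-dimensional subspace of $\cE'$, since the orders of its poles are bounded. A finite linear system which depends rationally on $\xi$ and is solvable for generic $\xi$ has a rational solution. Restricting this solution to a generic affine hyperplane and extending by homogeneity we obtain $S_{j+1}$.

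A translation from $\Gamma$ multiplies $K$ on the right by a series independent of $x$. Therefore for any series $f(\xi)$ with constant coefficients the operator $KfK^{-1}$ is periodic, and it lies in $\cC$. Conversely, the highest symbol $a$ of an element of $\cC$ satisfies $\partial_\xi a=0$. By Lemma \ref{reg} it has no poles, so it is independent of $x$. Successive subtraction now shows that all elements of $\cC$ have the form $KfK^{-1}$.
\end{proof}

\section{Construction of quantum integrals in the elliptic case.}

The group $\widehat W$ acts on $\cC$ through the finite group $W$. By averaging, every element of $F_j^W$ is the highest symbol of an element of $\cC^W$. We shall make such elements into differential operators one degree at a time.

The obstructions lie in the graded space $\cG$ of $\widehat W$-equivariant families $(g_H)$ of polynomials
\begin{equation}\label{gH}
g_H(\xi)=g_1(\eta)\zeta+g_3(\eta)\zeta^3+\dots+g_{2\mu-1}(\eta)\zeta^{2\mu-1},
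\end{equation}
indexed by the locus hyperplanes. As $\eta$ has $N-1$ components,
\begin{equation}\label{growth}
\dim\cG_{\le d}=O(d^{N-1}),\qquad\text{whereas}\qquad \dim\C[V]^W_{\le d}\sim\frac{d^N}{N!\,|W|}.
\end{equation}

\begin{theorem}\label{count}
For any locus potential the algebra $\cZ$ is commutative, $\gr\cZ\subset Q$, and for all $d$
\begin{equation}\label{bound}
\dim\cZ_{\le d}\ge\dim\C[V]^W_{\le d}-\dim\cG_{\le d}.
\end{equation}
\end{theorem}

\begin{proof}
The first two claims follow from Proposition \ref{bloch} and parts 2), 4) of Lemma \ref{local}.

Fix $d$ and let $-1\le r\le d$. Call an element $X\in\cC^W$ of order at most $d$ {\it $r$-good} if its components of degree greater than $r$ are polynomial in $\xi$, and for each $H\in\cH$ there is $A_H\in\cB_H$ such that $X-A_H$ has order at most $r$. Let $a_H$ be the component of degree $r$ of $X-A_H$. Since $[L,X-A_H]=-[L,A_H]\in\cB_H$, we have
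\begin{equation}\label{aH}
\partial_\xi a_H\in\gr\cB_H.
\end{equation}
In particular $a_H$ is regular.

{\it Step 1. For $r\ge0$ one can make $X_r$ polynomial by subtracting an element of $\cC^W$ of order at most $r$.} Along each $H$ the polar part of $X_r$ equals that of $(A_H)_r$, so it is polynomial in $\xi$. Choose a $W$-invariant decomposition $F_r=\C[V]_r\oplus F'$. The component of $X_r$ in $\cE\otimes F'$ has no poles in $x$. It is therefore an element of $F_r^W$, and we subtract an element of $\cC^W$ with this symbol.

{\it Step 2. If $X_r$ is polynomial, the obstruction to $X$ being $(r-1)$-good is an element of $\cG_r$.} Let $g_H$ be the sum of those terms of $a_H$ which contain $t^a\zeta^b$ with $a+b\notin E$. By Lemma \ref{local} it does not depend on the choice of $A_H$, and $X$ is $(r-1)$-good if and only if all $g_H$ vanish. The family $(g_H)$ is linear in $X$ and $\widehat W$-equivariant. For a mirror $g_H=0$, because $X$ and $A_H$ are invariant under the reflection.

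Let $H$ be a locus hyperplane. Both $\zeta\partial_t$ and $\partial_\eta$ preserve $a+b$, so (\ref{aH}) gives
$$
(\zeta\partial_t+\partial_\eta)g_H=0 .
$$
The degree of $g_H$ in $t$ is less than $2\mu$, whence $\partial_\eta^{2\mu}g_H=0$. For generic $\eta$ the operator $\partial_\eta$ raises the order of a pole along any given divisor in $H$. So the coefficients of $g_H$ are holomorphic on $H$. They descend to a compact torus and hence are constant. Then $\partial_tg_H=0$ as well, and $g_H$ has the form (\ref{gH}).

{\it Step 3. Counting.} Let $U_r$ be the space of $r$-good elements modulo elements of order at most $r$. For $r\geq0$ let $U'_r$ be the space of $r$-good elements with polynomial $X_r$, modulo elements of order less than $r$. By Step 1 the natural map $U'_r\to U_r$ is surjective, and its kernel is $\C[V]^W_r$. By Step 2 the space $U_{r-1}$ is the kernel of a linear map $U'_r\to\cG_r$. Hence
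$$
\dim U_{r-1}\ge\dim U_r+\dim\C[V]^W_r-\dim\cG_r.
$$
Since $U_d=0$, the dimension of $U_{-1}$ is at least the right-hand side of (\ref{bound}).

{\it Step 4. The space $U_{-1}$ embeds in $\cZ_{\le d}$.} Let $X$ be $(-1)$-good. Then $X_+=\sum_{j\ge0}X_j$ is an invariant differential operator. The component $X_{-1}=a_H$ is regular along every $H$, so it is independent of $x$. Therefore $[L,X_+]=-[L,X-X_+]$ has negative order. Being a differential operator, it is zero. The map $X\mapsto X_+$ is the required embedding.
\end{proof}

\begin{corollary}
The operator $L=\Delta-u$ is integrable for every locus potential $u$. If there are no locus hyperplanes, then $\gr\cZ=\C[V]^W$.
\end{corollary}

\begin{proof}
Let $p\in\C[V]^W$ be non-zero and homogeneous of degree $e$. By (\ref{growth}) and (\ref{bound}), for large $d$ the subspaces $p\,(\gr\cZ)_{\le d}$ and $(\gr\cZ)_{\le d+e}$ of $\C[V]^W_{\le d+e}$ have non-zero intersection. So the field of fractions of $\gr\cZ$ is $\C(V)^W$. We can therefore complete $\xi^2$ to a transcendence basis consisting of highest symbols of integrals. The second claim is the case $\cG=0$.
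\end{proof}

A {\it generalized Lam\'e operator} \cite{CEO} has the potential $\sum c_\alpha\wp(\alpha(x))$, where the $\alpha$ are affine functions, the potential is periodic with respect to a lattice of rank $2N$, and all its poles lie on locus hyperplanes. This is a locus potential with $\widehat W=\Gamma$. Algebraic integrability in the sense of \cite{BrEG,CEO} is the property stated in the next theorem.

\begin{theorem}\label{lame}
Every generalized Lam\'e operator is algebraically integrable. Namely, it belongs to a finitely generated commutative algebra $\cZ'\subset\cZ$ of Krull dimension $N$ such that, for a generic character $\lambda$ of $\cZ'$, the system
$$
Pf=\lambda(P)f,\qquad P\in\cZ',
$$
has a one-dimensional space of solutions near a generic point of $V$.
\end{theorem}

\begin{proof}
Let $\mathcal K$ be the field of fractions of $\cE$, and let $\mathcal D$ be the ring of differential operators over $\mathcal K$. It is a module over the commutative domain $\mathcal K\otimes\cZ$, with $\mathcal K$ acting on the left and $\cZ$ on the right. The element $1$ generates a free submodule, since the highest symbols of the integrals are constant.

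Here $W$ is trivial, so for large $d$ we have $2\dim\cZ_{\le d}>\dim_{\mathcal K}\mathcal D_{\le d+1}$. This gives relations
$$
a_i\cdot\partial_{x_i}=b_i\cdot1,\qquad a_i,b_i\in\mathcal K\otimes\cZ,\quad a_i\ne0,\quad i=1,\dots,N.
$$
Let $\cZ'$ be generated by $N$ independent integrals including $L$, together with the finitely many integrals occurring in the $a_i$ and $b_i$. Its Krull dimension is $N$, as $\dim\cZ_{\le d}=O(d^N)$.

Put $a=\prod a_i$. Left multiplication by $\partial_{x_i}$ extends to the localized module $\mathcal D[a^{-1}]$. By the above relations it preserves the $(\mathcal K\otimes\cZ')[a^{-1}]$-submodule generated by $1$. So $\mathcal D[a^{-1}]$ is free of rank one over this ring. Consequently $\mathcal D/\mathcal D\ker\lambda$ is one-dimensional over $\mathcal K$ whenever $(\mathrm{id}\otimes\lambda)(a)\ne0$. This dimension is the number of independent solutions near a generic point.
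\end{proof}

\section{Quasi-invariants as highest symbols.}

The estimate (\ref{bound}) need not be sharp, because the conditions at different hyperplanes may be dependent. The function $\psi_0$ allows us to close the gap.

\begin{theorem}\label{exact}
For any centred locus potential $\gr\cZ=Q$.
\end{theorem}

The proof is based on the following fact.

\begin{proposition}\label{action}
For a centred potential the space $Q$ has a structure of a $\cZ$-module with the following property. If $P\in\cZ$ has highest symbol $p$ and $q\in Q$ is homogeneous, then $P\cdot q=\pm pq+{}$terms of lower degree.
\end{proposition}

\begin{proof}
Let $\cB$ be the algebra of $W$-invariant differential operators with rational coefficients which have poles only on the hyperplanes $H\in\cH$ through $0$, and which lie in $\cB_H$ for each such $H$. The conditions defining $\cB_H$ pass to homogeneous components. So $\cB$ is graded by the {\it weight}, with $x_i$ of weight $1$ and $\partial_{x_i}$ of weight $-1$. By Lemma \ref{local} the highest symbols in $\cB$ are polynomial in $x$. Thus a non-zero homogeneous element of $\cB$ satisfies
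\begin{equation}\label{wo}
\text{weight}+\text{order}\ge0 .
\end{equation}

Let $P\in\cZ$ have order $d$ and highest symbol $p$. Near $0$ its coefficients are holomorphic functions divided by products of the $t_H$. The Taylor expansion of the numerators gives $P=\sum_wP^{[w]}$, with $P^{[w]}$ of weight $w$. Since $P\in\cB_H$ for all $H$, each $P^{[w]}$ lies in $\cB$, and $w\ge-d$ by (\ref{wo}). In particular $L_0=L^{[-2]}\in\cB$. The operator $P^{[-d]}$ has highest symbol $p$ and commutes with $L_0$.

The elements ${\bf e}=x^2/2$ and ${\bf f}=-L_0/2$ of $\cB$ generate a copy of $sl_2$, and the eigenvalues of $\operatorname{ad}[{\bf e},{\bf f}]$ are the weights. The operator $\operatorname{ad}{\bf e}$ lowers the order, and $\operatorname{ad}{\bf f}$ lowers the left-hand side of (\ref{wo}). So both are locally nilpotent, and
$$
\Phi=\exp(\operatorname{ad}{\bf e})\exp(-\operatorname{ad}{\bf f})\exp(\operatorname{ad}{\bf e})
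$$
is an automorphism of $\cB$ which reverses the weights. As $P^{[-d]}$ is a lowest weight vector of weight $-d$,
\begin{equation}\label{fourier}
\Phi(P^{[-d]})=\pm\frac1{d!}(\operatorname{ad}{\bf e})^dP^{[-d]}=\pm p(x).
\end{equation}

Next we show that $\psi_0^{-1}\cB\psi_0$ preserves $Q$, now regarded as a space of functions of $x$. By condition a), $Q$ consists of the invariant polynomials which lie in $\cO_H$ for all $H\ni0$. Near a generic point of such an $H$ write $\psi_0=t^{-\mu}g$, with $g$ holomorphic and invertible. Then $g\in\cO_H$. For a mirror this follows from symmetry. For a locus hyperplane it follows from $L_0\psi_0=0$ and part 3) of Lemma \ref{local}, whose proof applies to $L_0$. So $\psi_0\cO_H=t^{-\mu}\cO_H$, and this space is preserved by $\cB$. It follows that for $D\in\cB$ and $q\in Q$ the invariant rational function $\psi_0^{-1}D(\psi_0q)$ lies in $\cO_H$ for all $H\ni0$. It has no poles, and so belongs to $Q$.

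Now put
$$
P\cdot q=\sum_w\psi_0^{-1}\,\Phi(P^{[w]})(\psi_0q).
$$
The term with index $w$ lowers the degree by $w$, so the sum is finite. This is an action because the expansion at $0$ and $\Phi$ are multiplicative. Its leading term is given by (\ref{fourier}).
\end{proof}

We also need to know that (\ref{bound}) is sharp up to codimension two.

\begin{lemma}\label{codim}
Let $u$ be centred. If $N=1$, then $\gr\cZ=Q$. If $N\ge2$, then

1) $\dim Q_{\le d}-\dim\cZ_{\le d}=O(d^{N-2})$;

2) for any irreducible homogeneous polynomial $\pi$, the image of $Q_{\le d}$ in $\C[V]/(\pi)$ has dimension at least $cd^{N-1}$ for some $c>0$ and all large $d$.
\end{lemma}

\begin{proof}
Let $\rho:\C[V]^W\to\cG$ be the map which selects the terms of the form (\ref{gH}), so that $Q=\ker\rho$. Choose a unit normal to each locus hyperplane through $0$, and denote the set of these normals by $A$. Let $W_\alpha\subset W$ be the stabilizer of the line $\C\alpha$. By condition a), $\cG=\bigoplus\cG^\alpha$, where $\alpha$ runs over representatives of the $W$-orbits of these lines and $\cG^\alpha$ is the space of $W_\alpha$-invariant polynomials (\ref{gH}) for $H=\alpha^\perp$.

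Let $\kappa$ be the largest $\mu_H$ among the locus hyperplanes. Put
$$
\delta_\alpha=\prod_{\beta\in A\setminus\{\alpha\}}\big((\beta,\xi)(s_\alpha\beta,\xi)\big)^{2\kappa},\qquad
\Sigma_\alpha f=\sum_{w\in W/W_\alpha}w(\delta_\alpha f),\quad f\in\C[V]^{W_\alpha}.
$$
The polynomial $\delta_\alpha$ is $W_\alpha$-invariant, even in $\zeta=(\alpha,\xi)$, and not divisible by $\zeta$. Its degree $e$ does not depend on $\alpha$. The invariant $\Sigma_\alpha f$ is congruent to $\delta_\alpha f$ modulo $\zeta^{2\kappa}$, and it is divisible by $(\beta,\xi)^{2\kappa}$ for $\beta\in A$ outside $\pm W\alpha$.

It follows that $\rho\Sigma_\alpha$ maps $\cG^\alpha$ injectively into itself, raising degrees by $e$. Hence
$$
\dim Q_{\le d}\le\dim\C[V]^W_{\le d}-\dim\cG_{\le d-e}.
$$
If $N=1$, then $e=0$, and (\ref{bound}) gives $\gr\cZ=Q$. If $N\ge2$, then $\dim\cG_r=O(r^{N-2})$, and (\ref{bound}) gives 1).

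To prove 2), suppose first that $\pi=(\alpha,\xi)$ with $\alpha\in A$. For $f\in\C[\eta]^{W_\alpha}$ the polynomial $\Sigma_\alpha f$ lies in $Q$ and equals $\delta_\alpha f$ modulo $\pi$, which gives the estimate. For any other $\pi$ use the inclusion
$$
\prod_{\beta\in A}(\beta,\xi)^{2\kappa}\cdot\C[V]^W\subset Q
$$
and the fact that the $(N-1)$-dimensional domain $\C[V]/(\pi)$ is finite over the image of $\C[V]^W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We may assume that $N\ge2$. Let $q\in Q$ be non-zero and homogeneous of degree $e$, and put
$$
I=\{P\in\cZ:\ P\cdot q\in\cZ\cdot1\}.
$$
By Proposition \ref{action} the map $P\mapsto P\cdot1$ is injective and takes order to degree. The map $P\mapsto P\cdot q$ embeds $\cZ_{\le d}/I_{\le d}$ in $Q_{\le d+e}/(\cZ_{\le d+e}\cdot1)$. By part 1) of Lemma \ref{codim}, the space $(\gr I)_{\le d}$ therefore has codimension $O(d^{N-2})$ in $Q_{\le d}$. By part 2), $I\neq0$ and {\it the highest symbols of the elements of $I$ have no common factor.}

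For non-zero $P\in I$ with highest symbol $p$, define $P'\in\cZ$ by $P\cdot q=P'\cdot1$. The highest symbol of $P'$ is $\pm pq$. For two such elements commutativity gives
$$
P_2P_1'\cdot1=P_1P_2\cdot q=P_1P_2'\cdot1,
$$
whence $P_2P_1'=P_1P_2'$. So the element $X=P'P^{-1}$ of $\cC^W$ does not depend on $P$. Its highest symbol is $\pm q$.

All components of $P^{-1}$, and therefore those of $X$, lie in $\cE\otimes\C[\xi][p^{-1}]$. This holds for a family of polynomials $p$ without a common factor, so the components of $X$ are polynomial in $\xi$. Thus $X\in\cZ$ and $q\in\gr\cZ$.
\end{proof}

Together with Proposition \ref{examples} and the results of Section 4, this proves part 2) of the main theorem, including the case $k=-1$.

\section{Algebra $\Lambda_{R,B}$ and the trigonometric integrals.}

Now let $L$ be the operator (\ref{L}) with $\phi=\sinh^{-2}$, and put
$$
\Gamma_0=\{x:(M,x)\subset\pi i\Z\},\qquad V_\R=\{x:(M,x)\subset\R\}.
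$$
Here $\cZ$ is the algebra of $W_0\ltimes\Gamma_0$-invariant differential operators which commute with $L$ and have meromorphic coefficients with poles on the hyperplanes $\sinh(\alpha,x)=0$. We write $\Lambda$, $\Lambda^0$ for $\Lambda_{R,B}$, $\Lambda^0_{R,B}$ if $k\neq-1$, and put $\Lambda=\Lambda^0=\C[V]^{W_0}$ if $k=-1$. Clearly $\gr\Lambda\subset\Lambda^0$.

In terms of the components of the symbol, the equation $[\Delta-u,P]=0$ for an operator of order $d$ has the triangular form
\begin{equation}\label{tri}
2\partial_\xi P_r=-\Delta_xP_{r+1}+[u,P]_{r+1},
\end{equation}
where the right-hand side involves only $u$ and $P_{r+1},\dots,P_d$.

The hyperplanes $\alpha^\perp$ divide $V_\R$ into chambers. In the tube $C+iV_\R$ over a chamber $C$, an integral $P$ has a Fourier expansion
$$
P=\sum_{\nu\in M}e^{-2(\nu,x)}P^{(\nu)}(\xi).
$$
The operator $\partial_\xi$ multiplies the $\nu$-th term by $-2(\nu,\xi)$. So (\ref{tri}) shows that the highest symbol of $P$ is constant. It also shows, by descending induction on $r$, that only sums of roots positive on $C$ (including the empty sum) occur as $\nu$. Hence
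$$
\varphi_C(P)=P^{(0)}
$$
defines a homomorphism $\cZ\to\C[V]$, the {\it Harish-Chandra homomorphism}. It preserves highest symbols, so it is injective, and $\varphi_C(L)=\xi^2$.

\begin{theorem}\label{HC}
The homomorphism $\varphi=\varphi_C$ does not depend on $C$ and maps $\cZ$ isomorphically onto $\Lambda$. Moreover, $\gr\Lambda=\Lambda^0$.
\end{theorem}

\begin{proof}
We first show that $\varphi(\cZ)\subset\Lambda$, by the usual reduction to rank one. Let $C$, $C'$ be chambers with a common wall in $\alpha^\perp$. Average $P$ over translations by the compact torus $(iV_\R\cap\alpha^\perp)/(\Gamma_0\cap\alpha^\perp)$. The result $P^\alpha$ is defined in the tube over the union of $C$, $C'$ and their common wall, and its coefficients are meromorphic functions of $z=(\alpha,x)$ alone.

Over $C$ the averaging keeps the Fourier terms with $\nu\in\R\alpha$. These form a face of the cone spanned by the positive roots, so the averaging is multiplicative. Hence $P^\alpha$ commutes with
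$$
L^\alpha=(\alpha,\alpha)\ell_2+\Delta_y,\qquad \ell_2=\partial_z^2-u_\alpha(z),
$$
where $y$ denotes coordinates on $\alpha^\perp$. Thus $P^\alpha$ is a polynomial in the $\partial_y$ whose coefficients are ordinary differential operators commuting with $\ell_2$. Such operators have constant leading coefficients. The limits of $P^\alpha$ as $\operatorname{Re}z\to\pm\infty$ are $\varphi_C(P)$ and $\varphi_{C'}(P)$.

If $\alpha$ is real, these ordinary operators are invariant under $z\to-z$, so they are polynomials in $\ell_2$. If $\alpha$ is imaginary, then $\ell_2=\partial_z^2-2\sinh^{-2}z$. This operator commutes with no operator of order one, so its centralizer is generated by $\ell_2$ and
$$
\ell_3=(\partial_z-\coth z)\,\partial_z\,(\partial_z+\coth z).
$$
At both ends $\ell_2\to\partial_z^2$ and $\ell_3\to\partial_z^3-\partial_z$. So $\varphi_C=\varphi_{C'}$ in either case. Hence $\varphi$ is independent of the chamber, and $p=\varphi(P)$ is $W_0$-invariant. Furthermore, each of the two limits takes equal values at $\partial_z=1$ and $\partial_z=-1$. For imaginary $\alpha$ this means that $p(\xi+\alpha)=p(\xi-\alpha)$ when $(\alpha,\xi)=0$. Thus $\varphi(\cZ)\subset\Lambda$, and
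\begin{equation}\label{upper}
\dim\cZ_{\le d}\le\dim\Lambda_{\le d}\le\dim\Lambda^0_{\le d}.
\end{equation}

It remains to produce $\dim\Lambda^0_{\le d}$ linearly independent integrals of order at most $d$. Take $\Omega=\pi i\Z+T\Z$ and let $T\to+\infty$. Then $\wp(z)-\frac13\to\sinh^{-2}z$ locally uniformly away from the poles. Let $V_{\rm reg}$ be the complement of the hyperplanes $\sinh(\alpha,x)=0$, and fix a ball $U$ whose closure lies in $V_{\rm reg}$. By part 2) of the main theorem, for each $T$ the elliptic integrals of order at most $d$ form a space of dimension $\dim\Lambda^0_{\le d}$. Choose a basis of it which is orthonormal for the $L^2$-norm of the coefficients on $U$.

We claim that the coefficients of these bases are locally bounded on $V_{\rm reg}$, uniformly for large $T$. This is clear inside $U$. Assume it for the components of degree greater than $r$. By Cauchy's estimates the right-hand side of (\ref{tri}) is then locally bounded. Given $x_1\in V_{\rm reg}$, choose $x_0\in U$, $x_0\neq x_1$, and join the two points by a path which avoids the poles and lies in the complex line through them. Integrating (\ref{tri}) along this path and the nearby ones, we bound $P_r(x,\xi)$ for all $(x,\xi)$ near $(x_1,x_1-x_0)$. Since $P_r$ is a polynomial of degree $r$ in $\xi$, its coefficients are bounded near $x_1$. This proves the claim.

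By Montel's theorem the bases converge on $V_{\rm reg}$ along a sequence $T\to\infty$. The limits are orthonormal and $W_0\ltimes\Gamma_0$-invariant, and they commute with $L$. By Lemma \ref{local}, for large $T$ the coefficients multiplied by $\prod_{\alpha\in R_+}\sinh^d(\alpha,x)$ are holomorphic on any given ball. By the maximum principle these products converge across the hyperplanes too, so the limits are meromorphic and lie in $\cZ$. Hence both inequalities in (\ref{upper}) are equalities, and the theorem follows.
\end{proof}

This proves part 1) of the main theorem, and part 3) for $k\ne-1$. Integrability follows because $\gr\cZ$ is the same as in the elliptic case. If $k=-1$, an imaginary root $\alpha$ lies in the hyperplane $\alpha^\perp$. A polynomial on this hyperplane with period $2\alpha$ is constant along $\alpha$, so $\Lambda_{R,B}=\Lambda^0_{R,B}$. The main theorem is proved.

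\begin{remark}
The orders of the integrals can now be read off from $\Lambda^0_{R,B}$. For example, for $G(1,2)$ the algebra $\C[V]^{W_0}$ has generators of degrees $2,2,6$, and the imaginary roots form one orbit. Take $\alpha=e_1-e_4$ and $y=(e_4,x)$. By symmetry the restriction of $\partial_\alpha p$ to $\alpha^\perp$ lies in $y\,\C[y^2,x^2]$, and all such polynomials arise already from $p\in\C[y^2,x^2]$. So for every $k\ne0,-1$ the Poincar\'e series of the trigonometric and of the elliptic integrals is
$$
\frac1{(1-z^2)^2(1-z^6)}-\frac{z^2}{(1-z^2)^2}=\frac{1-z^2+z^8}{(1-z^2)^2(1-z^6)}.
$$
The first invariant integral which is not a polynomial in $L$ has order six.
\end{remark}

\section*{Concluding remarks.}

Our construction reduces the search for an integral of a given order to finitely many linear problems. It does not give closed formulas like the recurrence of \cite{SV} for the classical series, and it would be good to have them, at least for the operator (\ref{Ino}). The difference operators introduced in \cite{SV} are not considered here.

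For a locus potential which is not centred we have proved integrability, but we have not determined $\gr\cZ$. It can be smaller than $Q$: already for $N=1$ there are two-gap elliptic potentials with $\mu=1$ at every pole, and they have no integral of order three. A natural guess is that in general $\mu_H$ should be replaced by the genus of the one-dimensional potential formed by all the terms parallel to $H$.

\begin{thebibliography}{99}

\bibitem{BC} Yu. Berest, O. Chalykh, {\it Deformed Calogero--Moser operators and ideals of rational Cherednik algebras.} Comm. Math. Phys. {\bf 400} (2023); arXiv:2002.08691.

\bibitem{BEG} Yu. Berest, P. Etingof, V. Ginzburg, {\it Cherednik algebras and differential operators on quasi-invariants.} Duke Math. J. {\bf 118} (2003), 279--337.

\bibitem{BrEG} A. Braverman, P. Etingof, D. Gaitsgory, {\it Quantum integrable systems and differential Galois theory.} Transform. Groups {\bf 2} (1997), 31--56.

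\bibitem{Ch} O. Chalykh, {\it Darboux transformations for multidimensional Schr\"odinger operators.} Russian Math. Surveys {\bf 53} (1998), no. 2.

\bibitem{CEO} O. Chalykh, P. Etingof, A. Oblomkov, {\it Generalized Lam\'e operators.} Comm. Math. Phys. {\bf 239} (2003), 115--153; arXiv:math/0212029.

\bibitem{CFV} O. Chalykh, M. Feigin, A. Veselov, {\it Multidimensional Baker--Akhiezer functions and Huygens' principle.} Comm. Math. Phys. {\bf 206} (1999), 533--566.

\bibitem{Cher} I. Cherednik, {\it Elliptic quantum many-body problem and double affine Knizhnik--Zamolodchikov equation.} Comm. Math. Phys. {\bf 169} (1995), 441--461.

\bibitem{ER} P. Etingof, E. Rains (with an appendix by M. Feigin), {\it On Cohen--Macaulayness of algebras generated by generalized power sums.} Comm. Math. Phys. {\bf 347} (2016); arXiv:1507.07485.

\bibitem{F} M. Feigin, {\it Generalized Calogero--Moser systems from rational Cherednik algebras.} Selecta Math. {\bf 18} (2012), 253--281; arXiv:0809.3487.

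\bibitem{FVV} M. Feigin, M. Vasilev, M. Vrabec, {\it Generalised spin Calogero--Moser systems from Cherednik algebras.} arXiv:2509.14099.

\bibitem{GW} F. Gesztesy, R. Weikard, {\it Picard potentials and Hill's equation on a torus.} Acta Math. {\bf 176} (1996), 73--107.

\bibitem{HLNR} M. Halln\"as, E. Langmann, M. Noumi, H. Rosengren, {\it Higher order deformed elliptic Ruijsenaars operators.} Comm. Math. Phys. {\bf 392} (2022); arXiv:2105.02536.

\bibitem{HO} G. Heckman, E. Opdam, the series {\it Root systems and hypergeometric functions I--IV.} Compositio Math. {\bf 64} (1987) and {\bf 67} (1988).

\bibitem{Kh} L. Khodarinova, {\it Quantum integrability of the deformed elliptic Calogero--Moser problem.} J. Math. Phys. {\bf 46} (2005); arXiv:math-ph/0406066.

\bibitem{Kr} I. Krichever, {\it Integrable linear equations and the Riemann--Schottky problem.} arXiv:math/0504192.

\bibitem{OP} M. Olshanetsky, A. Perelomov, {\it Quantum integrable systems related to Lie algebras.} Phys. Rep. {\bf 94} (1983), 313--404.

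\bibitem{OS} T. Oshima, H. Sekiguchi, {\it Commuting families of differential operators invariant under the action of a Weyl group.} J. Math. Sci. Univ. Tokyo {\bf 2} (1995), 1--75.

\bibitem{Serga} V. Serganova, {\it On generalizations of root systems.} Comm. Algebra {\bf 24} (1996), 4281--4299.

\bibitem{SV} A.N. Sergeev, A.P. Veselov, {\it Deformed quantum Calogero--Moser problems and Lie superalgebras.} Comm. Math. Phys. {\bf 245} (2004), 249--278; arXiv:math-ph/0303025.

\bibitem{SV2} A.N. Sergeev, A.P. Veselov, {\it $BC_\infty$ Calogero--Moser operator and super Jacobi polynomials.} Adv. Math. {\bf 222} (2009); arXiv:0807.3858.

\bibitem{SV3} A.N. Sergeev, A.P. Veselov, {\it Dunkl operators at infinity and Calogero--Moser systems.} Int. Math. Res. Not. (2015); arXiv:1311.0853.

\bibitem{Sh} T. Shiota, {\it Characterization of Jacobian varieties in terms of soliton equations.} Invent. Math. {\bf 83} (1986), 333--382.

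\end{thebibliography}

\end{document}
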